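\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}{Claim}
\def\A{\mathcal A}\def\B{\mathcal B}\def\C{\mathcal C}\def\F{\mathcal F}
\def\I{\mathcal I}\def\R{\mathcal R}\def\cS{\mathcal S}\def\T{\mathcal T}
\def\U{\mathcal U}\def\W{\mathcal W}\def\cP{\mathcal P}\def\E{\mathbb E}
\def\sd{\mathbin{\triangle}}

\title{$t$-intersecting families of sets are typically contained in Frankl families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A family of $k$-subsets of $[n]$ is \emph{$t$-intersecting} if any two of its members share at least $t$ points. By the Complete Intersection Theorem of Ahlswede and Khachatrian, the maximum size of such a family is attained by a Frankl family. We prove the counting version of this theorem in its whole range. If $k\ge t+2$ and $n>2k-t$, then almost all $t$-intersecting families lie in a Frankl family of maximum size, unless $(t,n)$ is $(1,2k)$, $(1,2k+1)$ or $(2,2k-1)$, where this is known to be false. This gives the number of $t$-intersecting families up to a factor $1+o(1)$ as $n\to\infty$, uniformly in $k$ and $t$. The proof combines symmetrization, exterior algebra, graph containers and Talagrand's isoperimetric inequality.
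\end{abstract}

\noindent{\small\textbf{\textit{Keywords---}} Extremal combinatorics, Complete Intersection Theorem, Graph container method}

\section{Introduction}

When an extremal problem has been solved, one may ask whether the extremal examples also account for almost all of the objects under consideration. The model result is due to Erd\H{o}s, Kleitman and Rothschild~\cite{EKRo}: a typical triangle-free graph is bipartite. Here we answer this question for the Complete Intersection Theorem.

A family $\F\subseteq\binom{[n]}k$ is \emph{$t$-intersecting} if $|A\cap B|\ge t$ for all $A,B\in\F$. It is \emph{trivial} if some $t$ points lie in all of its members. Write $I(n,k,t)$ for the number of $t$-intersecting families and $M=M(n,k,t)$ for their maximum size.

For $t=1$ and $n\ge2k$, the Erd\H{o}s--Ko--Rado theorem~\cite{EKR} gives $M=\binom{n-1}{k-1}$. Following~\cite{BDDLS,BDLST,FK}, Balogh, Garcia, Li and Wagner~\cite{BGLW} proved that almost all intersecting families are trivial when $n\ge2k+100\ln k$, and conjectured that $n\ge 2k+2$ suffices. This was recently confirmed by Yang~\cite{Yang} for $n\ge2k+3$ and by Li~\cite{Li} for $n=2k+2$.

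\begin{thm}[Balogh--Garcia--Li--Wagner~\cite{BGLW}, Yang~\cite{Yang}, Li~\cite{Li}]\label{thm:one}
If $n\ge2k+2$ and $k\to\infty$, then almost all intersecting families are trivial, and $I(n,k,1)=(n+o(1))2^{\binom{n-1}{k-1}}$.
\end{thm}

For general $t$ the extremal families are more varied. A \emph{window} is a set $W\subseteq[n]$ of size $t+2r$, where $0\le r\le k-t$. Its \emph{Frankl family}~\cite{Fr78} is
\[
\F_W:=\Big\{A\in\tbinom{[n]}k:\ |A\cap W|\ge t+r\Big\}.
\]

\begin{thm}[Ahlswede--Khachatrian~\cite{AK}]
Let $k>t$, $n>2k-t$ and $(t,n)\ne(1,2k)$. Then $M=\max_W|\F_W|$, and the maximum is attained exactly when
\[
r^*-1\le r\le r^*,\qquad\text{where}\quad r^*:=\frac{(k-t+1)(t-1)}{n-2(k-t+1)}.
\]
\end{thm}

We call these one or two values of $r$, and the corresponding windows, \emph{optimal}. The known enumeration concerns the range in which only $r=0$ is optimal.

\begin{thm}[Balogh--Das--Delcourt--Liu--Sharifzadeh~\cite{BDDLS}]\label{thm:bddls}
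Let $k\ge t+2$. Put $\eta=k+8\ln k$ if $t=1$; $\eta=31$ if $t\ge2$ and $k=t+2$; $\eta=12\ln k$ if $t=2$ and $k\ge5$; and $\eta=1$ otherwise. If $n\ge(t+1)(k-t+1)+\eta$ and $n\to\infty$, then almost all $t$-intersecting families are trivial, and $I(n,k,t)=\big(\binom nt+o(1)\big)2^{\binom{n-t}{k-t}}$.
\end{thm}

Apart from what follows by taking complements, we know of no asymptotic formula for $n<(t+1)(k-t+1)$. Our main result covers all parameters.

\begin{thm}\label{thm:main}
Let $t=t(n)\ge1$ and $k=k(n)\ge t+2$ satisfy $n>2k-t$ and
\[
(t,n)\notin\{(1,2k),\ (1,2k+1),\ (2,2k-1)\}.
\]
Then, as $n\to\infty$, almost all $t$-intersecting families in $\binom{[n]}k$ are contained in a Frankl family of maximum size, and
\[
I(n,k,t)=(1+o(1))\sum_{r\ \mathrm{optimal}}\binom n{t+2r}\,2^{M(n,k,t)}.
\]
\end{thm}

In particular, $\eta=1$ already makes almost all families trivial for every $t\ge2$. At the other end of the range lies the setting of the $4m$-conjecture of Erd\H{o}s, Ko and Rado, which is the hardest case of our proof. There we obtain
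\[
I(4p,2p,2)=(1+o(1))\binom{4p}{2p}\,2^{\frac12\left(\binom{4p}{2p}-\binom{2p}p^2\right)}.
\]

The parameters left out of Theorem~\ref{thm:main} are already understood. If $n\le2k-t$, every family is $t$-intersecting. If $k\le t+1$, every $t$-intersecting family lies in some Frankl family. In the three listed cases the conclusion fails. Indeed, $I(2k,k,1)=3^{\frac12\binom{2k}k}$, and almost all intersecting families on $2k+1$ points are non-trivial~\cite{BDLST,BGLW}; Li~\cite{Li} determined their number asymptotically. Finally, $I(2k-1,k,2)=I(2k-1,k-1,1)$ by complementation.

Section~\ref{sec:prelim} collects our tools, states an expansion theorem and outlines the argument. The proof then splits according to whether $n-2k+t$ is large (Section~\ref{sec:large}) or small (Section~\ref{sec:small}). The expansion theorem is proved in Section~\ref{sec:exp}.

\subsection{Notation}
In a graph, $N(\A)$ is the set of vertices with a neighbor in $\A$, and $e(\A,\B)$ is the number of adjacent pairs in $\A\times\B$. We write $A^c=[n]\setminus A$ and $A-y+x=(A\setminus\{y\})\cup\{x\}$. The \emph{density} of $\A$ in $\B$ is $|\A\cap\B|/|\B|$. A family is \emph{$T$-symmetric} if it is invariant under all permutations of $T\subseteq[n]$. The logarithm $\log$ is binary. Implicit constants are absolute, and $c$ denotes a positive absolute constant that may change from line to line.

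\section{Preliminary}\label{sec:prelim}

\subsection{Relation to independent sets}
Put
\[
m:=k-t+1,\qquad s:=n-2k+t,\qquad q:=t+s-2,
\]
so that $n=2m+q$ and $r^*=m(t-1)/q$. Join two members $A,B$ of $V:=\binom{[n]}k$ if $|A\sd B|\ge2m$. The independent sets of this graph are exactly the $t$-intersecting families. The \emph{deficit} of an independent set $\I$ is $\delta(\I):=M-|\I|$.

Taking complements keeps $m$, interchanges $t$ and $s$, and maps $\F_W$ to $\F_{W^c}$. So we may assume $t\le s$. The case $t=1$ is covered by Theorem~\ref{thm:one} when $k\to\infty$ and by Theorem~\ref{thm:bddls} when $k$ is bounded. From now on $n$ is large,
\[
2\le t\le s\qquad\text{and}\qquad m\ge3.
\]

Fix a window $W$ of size $t+2r$, and put $u:=m-1-r$, so that $|W^c|=s+2u$. The \emph{type} of a set $Z$ is $(|Z\cap W|,|Z\setminus W|)$. For $A\in V$ write $\tilde A:=A\sd W$, and for $j\ge1$ let
\[
X_j:=\{A:\tilde A\text{ has type }(r+j,u+j)\},\qquad
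Y_j:=\{A:\tilde A\text{ has type }(r-j+1,u-j+1)\}.
\]
The $Y_j$ partition $\F_W=\{A:|\tilde A|\le m-1\}$, and the $X_j$ partition $V\setminus\F_W$. We write $X_{\ge i}$ and $Y_{\ge i}$ for the unions over $j\ge i$. A set $A\in X_j$ is adjacent to $B\in Y_j$ exactly when $\tilde A\cap\tilde B=\emptyset$, and to $B\in Y_{j-1}$ exactly when $|\tilde A\cap\tilde B|\le1$. Define
\[
b:=|Y_1|=\binom{t+2r}r\binom{s+2u}u,\qquad d:=\binom{t+r-1}{t-1}\binom{s+u-1}{s-1}.
\]
Since $|Y_j|$ decreases with $j$, we have $|\F_W|\le mb$. For $r\ge1$, a direct count gives
\begin{equation}\label{eq:diff}
|\F_{[t+2r]}|-|\F_{[t+2r-2]}|=\binom{t+2r-2}{r-1}\binom{s+2u}u\frac{q(r^*-r)}{r(m-r)}.
\end{equation}

\subsection{Tools}
A \emph{left move} replaces $A$ by $A-y+x$, where $x<y$, $y\in A$ and $x\notin A$. A family is \emph{shifted} if it is closed under left moves. The \emph{shift} $S_{xy}$ makes this move on every member for which the result is not already in the family. To \emph{shift fully} is to apply each $S_{xy}$ once, in order of decreasing $y$. The result is always shifted; see~\cite{Fr87}. (Stability under $S_{xn}$ survives $S_{x'n}$, and stability under all the $S_{xn}$ survives shifts inside $[n-1]$.)

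\begin{prop}\label{prop:shift}
Applying the same shift to $\A$ and $\B$ increases neither $|\A\setminus\B|$ nor $e(\A,\B)$. If every single shift moves at most $\xi$ members of $\A$, then its full shift $\A^*$ satisfies $|\A^*\setminus\A|\le\binom n2\xi$.
\end{prop}
\begin{proof}
Shifts preserve sizes and inclusions, so considering $\A\cap\B$ gives the first assertion. Hence $|S\B\setminus\A|\le|\B\setminus\A|+|S\A\setminus\A|$ for every shift $S$, and induction gives the last assertion. For the edges, consider two orbits of the transposition $(xy)$. Their contribution can change only if both have size two, the first contains exactly one member of $\A$, and the second exactly one member of $\B$. After the shift both of these sets contain $x$, so their intersection has not become smaller.
\end{proof}

\begin{lemma}\label{lem:deg}
Every vertex outside $\F_W$ has at least $d$ neighbors in $\F_W$. If $W$ is optimal, then $d=\Omega(n^2)$.
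\end{lemma}
\begin{proof}
Take $W=[t+2r]$, so that $\F_W$ is shifted. A vertex of $X_1$ has $d$ neighbors in $Y_1$. Any vertex outside $\F_W$ can be brought to $X_1$ by left moves, and a left move does not increase the number of neighbors in a shifted family.

If $W$ is optimal, then $r\le m/2$, so $u\ge1$ and $s+u\ge n/4$. If $u\ge2$ and $s\ge3$, then $d\ge\binom{s+u-1}2$. If $s=2$, then $t=2$ and $d=(r+1)(u+1)\ge m^2/4$. If $u=1$, then $m\le4$ and $r^*\ge r\ge1$, so $t\ge q/4$ and $d\ge ts$.
\end{proof}

Suppose that $W'$ is a window for which $Z:=W\sd W'$ has two points. Then
\begin{equation}\label{eq:two}
\begin{split}
\cP&:=\F_W\setminus\F_{W'}=\{B\in Y_1:\tilde B\cap Z=\emptyset\},\qquad |\cP|\ge b/4,\\
\cP'&:=\F_{W'}\setminus\F_W=\{A\in X_1:Z\subseteq\tilde A\}.
\end{split}
\end{equation}

\begin{lemma}\label{lem:two}
Let $\xi\ge0$, and let $\I$ be independent with $|\I\cap(\cP\cup\cP')|\ge\max\{|\cP|,|\cP'|\}-\xi$. Then $\min\{|\I\cap\cP|,|\I\cap\cP'|\}\le4m\xi$.
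\end{lemma}
\begin{proof}
The graph between $\cP$ and $\cP'$ is the tensor product of two disjointness graphs, on the ground sets $W\setminus Z$ and $W^c\setminus Z$. Each joins the $a$-sets to the $a'$-sets of a $w$-set, for some $a,a'\le m$ and $w>a+a'$. The second normalized singular value of such a graph is $\sqrt{aa'/((w-a)(w-a'))}\le\sqrt{m/(m+1)}$.

Let $\alpha,\alpha'$ be the densities of $\I$ in $\cP,\cP'$, and put $p=\max\{|\cP|,|\cP'|\}$. The expander mixing lemma gives $\alpha\alpha'\le\frac m{m+1}(1-\alpha)(1-\alpha')$, that is,
$\alpha\alpha'\le m(1-\alpha-\alpha')\le m\xi/p$.
We may assume $\xi\le p/2$. Then $\max\{\alpha,\alpha'\}\ge1/4$, and the lemma follows.
\end{proof}

We need only the simplest container lemma, which goes back to Kleitman and Winston~\cite{KW}.

\begin{lemma}\label{lem:kw}
Fix $\C\subseteq V$ and $\psi\ge1$. For every independent $\I\subseteq\C$ there are a fingerprint $\T\subseteq\I$ and a container $\C'$, determined by $\T$, such that $\I\subseteq\C'\subseteq\C$, the graph induced by $\C'$ has maximum degree at most $\psi$, and $\psi|\T|\le|\C\setminus\C'|$.
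\end{lemma}
\begin{proof}
Start from $\C$. While some vertex has current degree above $\psi$, take the first one in a fixed order. If it lies in $\I$, add it to $\T$ and delete its neighbors. Otherwise delete it.
\end{proof}

\begin{thm}[Harper~\cite{Harper}, Talagrand~\cite{Tal}]\label{thm:tal}
Let $\A$ have density $0<p\le1/2$ in a discrete cube. Let $h_\A(Z)$ be the number of neighbors of $Z$ in $\A$ if $Z\notin\A$, and $0$ if $Z\in\A$. Then
$\E h_\A\ge p\log(1/p)$ and $\E\sqrt{h_\A}\ge cp\sqrt{\log(1/p)}$.
\end{thm}

\subsection{Symmetrization}
The next lemma is the generating set step of Ahlswede and Khachatrian~\cite{AK}. We add a comparison between the number of sets changed and the number gained. The proof does not use $t\le s$.

\begin{lemma}\label{lem:step}
Let $h\ge t+2\lfloor r^*\rfloor$, $H=[h]$, $T=H^c$ and $L=|T|$. Let $\I$ be shifted, independent and $(T\setminus\{h+1\})$-symmetric, but not $T$-symmetric. Then there is a shifted, independent, $T$-symmetric family $\I'$ such that $\gamma:=|\I'|-|\I|$ is positive and the following hold.
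\begin{itemize}
\item[(i)] $|\I\sd\I'|\le mn\gamma$. If $h\ge2tL$, then also $|\I\sd\I'|\le4L\gamma$.
\item[(ii)] All but at most $2n\gamma$ sets $A\in\I\setminus\I'$ satisfy $2|A\cap H|=h+t-1$, $h+1\in A$, and $A-y+z\in\I'$ for all $y\in A\cap T$ and $z\in H\setminus A$.
\end{itemize}
\end{lemma}
\begin{proof}
For $D\subseteq H$ and $a=k-|D|$, the \emph{fiber} of $D$ is $\{P\in\binom Ta:D\cup P\in\I\}$. It is empty, or full, or else $1\le a\le L-1$ and it consists of the sets containing $h+1$. In the last case we call $D$ \emph{critical of level $a$}. Let $\I^+$ and $\I^-$ arise by filling, respectively emptying, all critical fibers. Both are stable under shifts inside $H$. Since $\I$ is shifted, moving a point from $T$ to $H$ takes any member of $\I^+$ into $\I^-$.

Suppose that $D\cup P$ and $D'\cup P'$ are adjacent members of $\I^+$, with $D$ critical. Then $D'$ is critical and $P\cap P'=\emptyset$, since otherwise a permutation of $T$ would take both sets into $\I$. So the two fibers contain sets meeting exactly in $h+1$. This forces $|D\cap D'|=t-1$. It also forces $D\cup D'=H$, as otherwise we could move $h+1$, in one of the two sets, to an uncovered point of $H$. Thus the levels satisfy
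\[
a+a'=L-s+1 .
\]

Let $b_a$ be $\binom La$ times the number of critical sets of level $a$. Their fibers contribute $ab_a/L$ members to $\I$. If level $a$ has no partner $a'=L-s+1-a$ in $[L-1]$, fill its critical fibers. If $a\ne a'$ are partners and $b_a\ge b_{a'}$, fill those of level $a$ and empty those of level $a'$. This changes at most $2b_a$ sets and gains at least $b_a(s-1)/L$. In both cases the change is at most $2L$ times the gain.

It remains to treat a level with $2a=L-s+1$. Here $h=t+2r-1$ with $r=m-a>r^*$, and each critical set misses $r$ points of $H$. Some $x\in H$ is missed by a fraction $\phi\ge r/h$ of them. Fill the fibers of these, no two of which cover $H$, and empty the others. The gain is $(\phi-a/L)b_a$, and the change is at most $\min\{1,\phi+a/L\}b_a$. Now $rL-ah=q(r-r^*)$ is a positive integer, so the ratio of change to gain is at most $(rL+ah)/(rL-ah)\le mn$. If $h\ge2tL$, it is at most $4L$, because
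\[
\frac rh-\frac aL=\frac{s-1}{2L}-\frac{t-1}{2h}\ge\frac1{4L}.
\]

The new family is independent and $T$-symmetric. Apply shifts inside $H$ until it is stable under them, and call the result $\I'$. These shifts fix $\I$ and $\I^\pm$ and preserve $|A\cap T|$. By Proposition~\ref{prop:shift}, the change on each level does not grow, and $\I^-\subseteq\I'\subseteq\I^+$. Hence $\I'$ is shifted, and (i) and (ii) hold. Finally $\gamma>0$, since $\I'\ne\I$.
\end{proof}

Taking complements and reversing the order of $[n]$ gives a mirror version of the lemma. It makes a family $[L]$-symmetric, provided that $L\le t+2\lceil r^*\rceil-2$. We call an application of either version a \emph{step}.

\begin{cor}\label{cor:shifted}
From any shifted independent $\I$, finitely many steps lead to a subfamily of $\F_{[w]}$ for some optimal window $[w]$. In particular, $|\I\sd\F_{[w]}|\le mn\,\delta(\I)$.
\end{cor}
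\begin{proof}
Make steps for as long as possible, and put $r=\lfloor r^*\rfloor$ and $W=[t+2r]$. If $r^*$ is not an integer, the final family is $W$-symmetric and $W^c$-symmetric. If it had a member outside $\F_W$, then, being shifted, it would contain all of $X_1$, which is not independent.

If $r^*$ is an integer, the final family is symmetric in $W':=[t+2r-2]$ and in $W^c$. If it had a member outside $\F_W\cup\F_{W'}$, it would contain every set that has $t+r-2$ points in $W'$, contains $t+2r-1$ and avoids $t+2r$. Two such sets meet in only $t-1$ points. Moreover, the families $\cP$ and $\cP'$ in~\eqref{eq:two} are single orbits joined by an edge, so the final family misses one of them.
\end{proof}

\subsection{The expansion theorem}\label{sub:exp}
In this subsection and in Sections~\ref{sec:small} and~\ref{sec:exp} we assume $s<40\log n$, so that $n=(2+o(1))m$. Call a window \emph{admissible} if $|r-r^*|\le m^{0.9}$. For such a window put
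\[
\kappa:=q/m,\qquad J:=\lceil\sqrt r\,\rceil .
\]
Then $r=m^{1-o(1)}$, $r\le(1+o(1))u$ and $d=m^{(1-o(1))q}$. Both $(t-1)/r$ and $(s-1)/u$ equal $(1+o(1))\kappa$. Whenever the denominators are non-zero,
\[
\frac{|X_{j+1}|}{|X_j|}=\frac{(t+r-j)(s+u-j)}{(r+j+1)(u+j+1)},\qquad
\frac{|X_j|}{|Y_j|}=\prod_{l=r-j+2}^{r+j}\Big(1+\frac{t-1}l\Big)\prod_{l=u-j+2}^{u+j}\Big(1+\frac{s-1}l\Big).
\]
Hence $|X_j|$ and $|Y_j|$ are $\Theta(b)$ for $j\le J$, and for all $j$,
\begin{equation}\label{eq:levels}
|X_j|=O\big(b\exp(-cj^2/r)\big),\qquad 0\le|X_j|-|Y_j|=O(\kappa j|X_j|).
\end{equation}
(The last bound is trivial for $j>r/2$, where $\kappa j=\Omega(1)$.) Summing over $j$ gives
\begin{equation}\label{eq:half}
b=|V|m^{-1/2+o(1)},\qquad 0\le1-2M/|V|\le m^{-1/2+o(1)}.
\end{equation}

Although each $X_j$ is larger than its partner $Y_j$, small families outside $\F_W$ expand into $\F_W$, and they do so robustly.

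\begin{thm}[Expansion theorem]\label{thm:exp}
Let $W$ be admissible, $i\in\{1,2\}$, $\cS\subseteq X_{\ge i}$ and $\R\subseteq Y_{\ge i}$. Put $f=|Y_{\ge i}\setminus\R|$, and let $\nu$ be the size of a largest matching between $\cS$ and $\R$.
\begin{itemize}
\item[(i)] We have $(1-o(1))|\cS|\le f+e(\cS,\R)/d$.
\item[(ii)] If $|\cS|\le b\exp(-K)$, where $\frac q8\ln m\le K\le\sqrt m$, then
\[
\Big(1+\frac{c\sqrt K}m\Big)|\cS|\le f+\frac{e(\cS,\R)}d+\frac\nu{10}.
\]
\end{itemize}
\end{thm}

\subsection{Outline of the proof of Theorem~\ref{thm:main}}
Let $\W$ be the set of optimal windows, and let $W,W'\in\W$ be distinct. For a random $A\in Y_1$, each point lies in $\tilde A$ with probability less than $1/2$, so $\E|A\sd W'|>m-1$. Thus $\F_W\not\subseteq\F_{W'}$, and Lemma~\ref{lem:deg} gives $|\F_W\cap\F_{W'}|\le M-\Omega(n^2)$. Since $|\W|\le2^n$, inclusion--exclusion shows that $(1-o(1))|\W|2^M$ families lie in some $\F_W$ with $W\in\W$. Call all other independent sets \emph{bad}. It remains to prove that
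\begin{equation}\label{eq:goal}
\text{the number of bad independent sets is }o(|\W|2^M).
\end{equation}

For $s\ge40\log n$, we show that the distance from an independent set to a Frankl family is at most $n^{O(1)}$ times its deficit. We then encode a maximal independent set using far fewer bits than this distance.

For $s<40\log n$ we use containers. We show that a container of small maximum degree holds few independent sets unless it holds one of nearly maximum size. A sharper stability result puts the latter close to a Frankl family, and Theorem~\ref{thm:exp} handles the count near that family. This division into far and near families follows~\cite{BGLW,Yang,Li}.

Ellis, Keller and Lifshitz~\cite{EKL} proved stability for the Complete Intersection Theorem for fixed $t$ and $k/n$ bounded away from $0$ and $1/2$. That range is not enough here, so we prove what we need. We borrow their idea of following a sequence of modifications while using a local estimate to keep the distance small.

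\section{Counting when $s$ is large}\label{sec:large}

\begin{lemma}\label{lem:local}
Let $W$ be optimal and $\I$ independent. If $g:=|\F_W\setminus\I|\le M/n^5$, then $g\le2mn\,\delta(\I)$.
\end{lemma}
\begin{proof}
Assume that $W$ is an initial segment. We will shift $\I$ without bringing it much closer to $\F_W$. Repeat the following round. First make the family stable under shifts inside $W$ and inside $W^c$. Then, if some $S_{xy}$ with $x\in W$ and $y\notin W$ moves more than $g/(4n^2)$ sets, apply it; otherwise stop. Throughout, the current family $\I$ satisfies $|\I\setminus\F_W|\le|\F_W\setminus\I|\le g$.

The quantity $\sum_jj(|\I\cap X_j|+|Y_j\setminus\I|)$ is initially at most $2gn$. It drops by at least one for each set moved by such an $S_{xy}$. So at most $8n^3$ of these shifts are applied.

Each of them reduces $|\F_W\setminus\I|$ by the number of sets $A$ in
\[
\mathcal L:=\{A\in X_1:x\notin A,\ y\in A\}
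\]
with $A\in\I$ and $A-y+x\notin\I$. Left moves inside $W\setminus\{x\}$ and inside $W^c\setminus\{y\}$ make $\mathcal L$ a distributive lattice, and $|\mathcal L|\ge b/4$. The first condition defines an up-set and the second a down-set, each of size at most $g$. By the FKG inequality~\cite{FKG}, the reduction is at most $4g^2/b$. Since $b\ge M/m$, the total reduction is at most $32n^3g^2/b\le g/4$.

When the process stops, shift fully to get $\I^*$. By Proposition~\ref{prop:shift}, $g/2\le|\F_W\setminus\I^*|\le g$. If there is another optimal initial segment $W'$, then $|\I^*\setminus\F_{W'}|\ge b/4-g\ge g/2$ by~\eqref{eq:two}. So Corollary~\ref{cor:shifted} gives $g/2\le mn\,\delta(\I)$.
\end{proof}

\begin{lemma}\label{lem:poly}
Let $\I$ be independent, with deficit $\delta$. Then $|\F_W\setminus\I|\le n^9\delta$ for some optimal $W$. If $m\le20$ and $\delta\le\sqrt n$, then $\I\subseteq\F_W$ for some optimal $W$.
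\end{lemma}
\begin{proof}
The first assertion is trivial for $\delta\ge M/n^9$. So assume either (a) $\delta<M/n^9$, or (b) $m\le20$ and $\delta\le\sqrt n$. Note that
\begin{equation}\label{eq:boot}
|\F_W\setminus\I|\le10m^2n\delta\quad\text{implies}\quad|\F_W\setminus\I|\le2mn\delta
\end{equation}
for optimal $W$. In case (a) this is Lemma~\ref{lem:local}. In case (b) we have $10m^2n\delta<d$, so Lemma~\ref{lem:deg} even gives $\I\subseteq\F_W$.

It therefore suffices to find an optimal $W$ with $|\F_W\setminus\I|\le2mn\delta$. By Corollary~\ref{cor:shifted}, the full shift of $\I$ has such a window. We undo the shifts one at a time. Suppose that $|\F_W\setminus S_{xy}\I|\le2mn\delta$, and let $W'$ be the image of $W$ under $(xy)$. The families $\I$ and $S_{xy}\I$ have equally many members in $\F_W\cap\F_{W'}$, and also in $\F_W\sd\F_{W'}$. If $W'=W$, we are done. Otherwise Lemma~\ref{lem:two} applies with $\xi=2mn\delta$. It shows that $\I$ misses at most $(4m+1)\xi\le10m^2n\delta$ members of one of $\F_W,\F_{W'}$. Now apply~\eqref{eq:boot}.
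\end{proof}

In~\cite{BDDLS}, a maximal family is encoded by at most $\frac12\binom{2m}m$ of its members, using F\"uredi's set-pairs inequality~\cite{Fu}. We need an encoding whose length is proportional to the distance from $\F_W$. It uses the exterior algebra construction of Lov\'asz~\cite{Lo} and F\"uredi~\cite{Fu}.

\begin{lemma}\label{lem:alg}
Fix a window $W$, and put $\theta=\max\{2^{1-s},\binom{2m}m/b\}$. Every maximal independent set $\I$ has a subfamily $\T$ with $|\T|\le\min\{4^m,\theta|\F_W\setminus\I|\}$ and
\[
\I=V\setminus N\big(\T\cup(\F_W\setminus N(\T))\big).
\]
\end{lemma}
\begin{proof}
Let $Q\subseteq P\subseteq\mathbb C^n$ be a generic flag in which $P$ has codimension $t-1$ and $Q$ has dimension $s-1$. Then $\dim P/Q=2m$. Contracting with $t-1$ linear forms defining $P$, and then reducing modulo $Q$, gives a linear map $\Phi:\bigwedge^k\mathbb C^n\to\bigwedge^m(P/Q)$. Let $v_A$ be the image of the standard basis vector indexed by $A$. It is the Pl\"ucker vector of the image of $\mathbb C^A\cap P$ in $P/Q$. By genericity,
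\[
v_A\wedge v_B=0\iff\mathbb C^{A\cap B}\cap P\ne0\iff|A\cap B|\ge t.
\]
The \emph{rank} of a family is the dimension spanned by its vectors $v_A$. Again by genericity, rank is invariant under permutations of $[n]$. The wedge pairing is non-degenerate, so an independent set has rank at most $R:=\frac12\binom{2m}m$.

The family $\F_W$ has rank exactly $R$. To see this, take $W=[t+2r]$ and specialize the flag, which cannot increase the rank. Let $P$ be defined by the first $t-1$ coordinates, and let $Q$ be spanned by the last $s-1$ basis vectors. The sets that contain the first $t-1$ points and avoid the last $s-1$ then give a basis of $\bigwedge^m(P/Q)$. Such a set lies in $\F_W$ when it contains a majority of the other $2r+1$ points of $W$, and exactly half of them do.

Choose a basis $\B\subseteq\F_W$ greedily, going through $Y_1,Y_2,\dots$ in order. We claim that $|\B\cap Y_j|\le\theta|Y_j|$. This is clear for $j=1$. For $j\ge2$, put $a=t+r+j-1\ge|W|/2$. The span of $Y_j$ is the image under $\Phi$ of $\bigwedge^a\mathbb C^W\otimes\bigwedge^{k-a}\mathbb C^{W^c}$. Let $Q_W$ be the projection of $Q$ to $\mathbb C^W$; it has dimension $\min\{s-1,|W|\}$. If $x_1+x_2\in Q$ with $x_1\in\mathbb C^W$ and $x_2\in\mathbb C^{W^c}$, then $\Phi(x_1\wedge\zeta)=-\Phi(x_2\wedge\zeta)$ for all $\zeta$. So, modulo the span of $Y_{j-1}$, the map $\Phi$ factors through $\bigwedge^a(\mathbb C^W/Q_W)\otimes\bigwedge^{k-a}\mathbb C^{W^c}$. As $a\ge|W|/2$, this space has dimension at most $2^{1-s}|Y_j|$, which proves the claim.

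Now permute $W$ and $W^c$ at random. The image of $\B$ is again a basis, and on average at most $\theta|\F_W\setminus\I|$ of its members lie outside $\I$. So $\I\cap\F_W$ has rank at least $R-\theta|\F_W\setminus\I|$. Hence there is $\T\subseteq\I$ of the required size such that $\T\cup(\I\cap\F_W)$ has the same span as $\I$, and therefore the same neighborhood. By maximality, $\I=V\setminus N(\T\cup(\I\cap\F_W))$. Intersecting with the independent set $\F_W$ gives $\I\cap\F_W=\F_W\setminus N(\T)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $s\ge40\log n$]
For~\eqref{eq:goal}, it suffices to show that the sum of $2^{|\I|}$ over all bad maximal independent sets $\I$ is $o(|\W|2^M)$.

\medskip\noindent\textbf{Case $m\le20$.} By Lemma~\ref{lem:poly}, each such $\I$ has deficit above $\sqrt n$. Choose $W\in\W$ with $\F_W\cap\I\ne\emptyset$. Then $|\tilde A|\le3m$ for all $A\in\I$. By Lemma~\ref{lem:alg}, each $W$ arises from only $n^{O(1)}$ families $\I$. So the sum is at most $|\W|n^{O(1)}2^{M-\sqrt n}$.

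\medskip\noindent\textbf{Case $m>20$.} For optimal $W$,
\[
mb\ge M\ge\binom{s+2m-2}{m-1}\ge\Big(1+\frac s{2m-2}\Big)^{m-1}\binom{2m-2}{m-1}.
\]
If $s\le2m-2$, the first factor on the right is at least $2^{s/2}\ge n^{20}$. Otherwise $s\ge n/3$, and it is at least $(n/120)^{20}$. So $\theta=O(n^{-19})$.

By Lemmas~\ref{lem:poly} and~\ref{lem:alg}, a maximal independent set of deficit $\delta$ is determined by some $W\in\W$ and a family $\T$ with $|\T|\le\delta/n^2$. If it is bad, then $\T\ne\emptyset$, so $\delta\ge n^2$. The sum is therefore at most $|\W|\sum_{\delta\ge n^2}2^{\delta/n}2^{M-\delta}=o(|\W|2^M)$.
\end{proof}

\section{Counting when $s$ is small}\label{sec:small}

Now let $s<40\log n$, and put
\[
\delta_0:=|V|m^{0.01-0.9q},\qquad\rho:=m\delta_0 .
\]
Note that $\log(|V|/\delta_0)=O(\log^2m)$. Since $q\ge2$, we have $\delta_0\le|V|m^{-1.79}$, and~\eqref{eq:half} gives
\begin{equation}\label{eq:rho}
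m^{0.03}\rho\le b\,m^{-q/8}\quad\text{for every admissible window.}
\end{equation}
So Theorem~\ref{thm:exp}(ii) applies whenever $|\cS|\le m^{0.03}\rho$.

By~\eqref{eq:diff}, $|\F_W|$ is unimodal in $r$. When $|r-r^*|$ is about $m^{0.9}/2$, its consecutive values differ by at least $|V|m^{-1.6-o(1)}$. Hence $|\F_W|\ge M-\delta_0$ implies $|r-r^*|\le m^{0.9}-1$.

We state three lemmas and deduce the theorem before proving them. An independent set $\I$ is \emph{close to $W$} if $|\F_W|\ge M-\delta_0$ and $|\I\setminus\F_W|\le\rho$.

\begin{lemma}\label{lem:stab}
Every independent set of deficit at most $\delta_0$ is close to some window.
\end{lemma}

\begin{lemma}\label{lem:sparse}
Let $\ell\in\{m^{0.48},m^{0.9}\}$, and let $\C\subseteq V$ induce a graph of maximum degree at most $\ell^q$. Let $\I$ be a largest independent subset of $\C$, and put $z(\C)=|\C\setminus\I|$ and $\delta^+(\C)=\max\{\delta(\I),\delta_0\}$. Then $z(\C)=O(q\ell\,\delta^+(\C))$. If $\ell=m^{0.48}$, then $z(\C)\le1.1\,\delta^+(\C)$.
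\end{lemma}

\begin{lemma}\label{lem:near}
For admissible $W$, the number of independent sets $\I$ with $0<|\I\setminus\F_W|\le2\rho$ is $o(2^{|\F_W|})$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $s<40\log n$]
Given an independent set, apply Lemma~\ref{lem:kw} to $V$ with $\psi=m^{0.9q}$, obtaining $\T_1$ and $\C_1$. Apply it again to $\C_1$ with $\psi=m^{0.48q}$, obtaining $\T_2$ and $\C_2$. Let $\delta=\delta^+(\C_2)\ge\delta^+(\C_1)$. Then $|\T_1|\le m^{-0.01}\delta_0$, and by Lemma~\ref{lem:sparse},
\[
m^{0.96}|\T_2|\le|\C_1|-|\C_2|\le z(\C_1)+\delta=O(qm^{0.9}\delta).
\]
So each value of $\delta$ arises from at most $\binom{|V|}{\le m^{-0.01}\delta}^2=2^{o(\delta)}$ containers $\C_2$.

Suppose that $\delta>\delta_0$, and write $z=z(\C_2)\le1.1\delta$. A maximal matching in $\C_2$ has at least $z/2$ edges. Hence $\C_2$ has at most
\[
2^{M-\delta+z}(3/4)^{z/2}\le2^{M-\delta+0.8z}\le2^{M-0.12\delta}
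\]
independent subsets. Summing over $\delta>\delta_0$ gives $o(2^M)$ independent sets.

If $\delta=\delta_0$, then Lemmas~\ref{lem:stab} and~\ref{lem:sparse} give an admissible $W$ with $|\C_2\setminus\F_W|\le\rho+1.1\delta_0\le2\rho$. By Lemma~\ref{lem:near}, each optimal $W$ accounts for $o(2^M)$ bad sets, and each other $W$ for at most $2^{|\F_W|+1}$. Since $q(r^*-r)$ is an integer, \eqref{eq:diff} and~\eqref{eq:half} show that a non-optimal admissible window has $|\F_W|\le M-|V|m^{-3}$. There are at most $2^n$ windows, so~\eqref{eq:goal} follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:stab}]
We first show that it is enough to be near the union of two neighboring Frankl families.

\begin{claim}\label{cl:union}
Let $\delta(\I)\le\delta_0$. Let $W,W'$ be windows with $|\F_W|\ge M-\delta_0$ and $|W\sd W'|\in\{0,2\}$. If $\U:=\I\setminus(\F_W\cup\F_{W'})$ has size at most $m^{0.01}\rho$, then $\I$ is close to $W$ or to $W'$.
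\end{claim}
\begin{proof}
Both windows are admissible. Suppose first that $Z=W\sd W'$ is non-empty, and take levels with respect to $W$. Theorem~\ref{thm:exp}(ii) with $i=2$ gives $|\U\cap X_{\ge2}|\le|Y_{\ge2}\setminus\I|$.

For each $D\subsetneq Z$, consider the classes $\{A\in X_1:\tilde A\cap Z=D\}$ and $\{B\in Y_1:\tilde B\cap Z=Z\setminus D\}$. The graph between them is biregular and non-empty, and the ratio of their sizes is $1+O(\kappa)$. By~\eqref{eq:two}, the first classes cover $\U\cap X_1$, and the second classes lie in $\F_W\cap\F_{W'}$. Altogether,
\[
|\U|\le|(\F_W\cap\F_{W'})\setminus\I|+O(\kappa|\U|).
\]
So Lemma~\ref{lem:two} applies with $\xi=\delta_0+O(\kappa|\U|)\le m^{0.02}\delta_0$. It gives $\F\in\{\F_W,\F_{W'}\}$ with $|\I\setminus\F|\le m^{0.03}\rho$. Such an $\F$ also exists if $W=W'$. Now Theorem~\ref{thm:exp}(ii) with $i=1$ gives
$|\I\setminus\F|/m\le|\F|-|\I|\le\delta_0$, as required.
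\end{proof}

Shift the given independent set fully, and then make steps as in Corollary~\ref{cor:shifted}. All families in this sequence have deficit at most $\delta_0$, and the last one is close to a window. We work backwards. Let $\I$ be followed by $\I'$, where $\I'$ is close to $W$. If $\I'=S_{xy}\I$, then Claim~\ref{cl:union} applies, with $W'$ the image of $W$ under $(xy)$.

Suppose next that $\I'$ comes from Lemma~\ref{lem:step}; the mirror version is treated in the same way. We have $W=[w]$ with $w\le h$. Indeed, otherwise a shift, or the transposition of $w$ and $w+1$, would fix $\I'$ and take $\F_W$ to some $\F_{W'}$ with $|W\sd W'|=2$. Then $|\I'|\le|\F_W\cap\F_{W'}|+2\rho\le M-b/4+2\rho$, contradicting~\eqref{eq:rho}.

Let $\mathcal E$ consist of the sets $A\in\I\setminus\F_W$ with the three properties in Lemma~\ref{lem:step}(ii). Then $|\I\setminus(\F_W\cup\mathcal E)|\le\rho+2n\delta_0=O(\rho)$. By Claim~\ref{cl:union} we may assume $\mathcal E\ne\emptyset$, so $h-w$ is odd. If $h=w+1$, then $\mathcal E\subseteq\F_{[w+2]}$, and Claim~\ref{cl:union} applies with $W'=[w+2]$.

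Let $h\ge w+3$. Every $A\in\mathcal E$ has $a\ge1$ points in $T$, where $|T|=2a+s-1$. Replace one of them by a point $z\notin A$, taking $z\in W$ if $A\in X_{\ge2}$ and $z\in H\setminus W$ if $A\in X_1$. The result lies in $\I'\setminus\F_W$. In the first case there are at least $ar$ ways to do this, and each result arises at most $(a+s)(t+r)$ times. In the second case there are $a(h-w-1)/2$ ways, and each result arises at most $(a+s)(h-w+3)/2$ times. Thus $|\mathcal E|=O(s\rho)$, and Claim~\ref{cl:union} applies with $W'=W$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sparse}]
Write $z=z(\C)$ and $\delta^+=\delta^+(\C)$. Every edge in $\C$ meets $\C\setminus\I$, so $e(\C,\C)\le2z\ell^q$. We use only this bound and the independence of $\I\subseteq\C$. By Proposition~\ref{prop:shift}, we may therefore assume that $\I$ and $\C$ are shifted.

Put $L=\lceil100q\ell\rceil$. Call the first $L$ points of $[n]$ the \emph{head} and the last $L$ points the \emph{tail}. Let $\Gamma$ be the group that permutes each of these two blocks. Starting from $\I$, make steps within the head or the tail whenever possible. Whenever the family is not maximal, add a vertex and shift fully. By Lemma~\ref{lem:step}(i), we end with a shifted, $\Gamma$-invariant, maximal independent set $\I'$ such that
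\[
|\I\sd\I'|\le4L\delta^+ .
\]

An orbit $O$ of $\Gamma$ on $V$ is \emph{balanced} if its members have between $L/2-L^{0.6}$ and $L/2+L^{0.6}$ points in each of the two blocks. The other orbits contain at most $|V|\exp(-cL^{0.2})=o(\delta_0)$ sets. For $A$ in a balanced orbit $O$, consider its neighbors $(A^c\cup P)\setminus Q$, where $P$ consists of $t-1$ head points of $A$, and $Q$ consists of $s-1$ tail points of $A^c$. They lie in a single orbit $O^*$. The map $O\mapsto O^*$ is injective, and $|O^*|=(1+O(qL^{-0.4}))|O|$. These edges form a biregular graph between $O$ and $O^*$, in which each $A\in O$ has degree at least $(L/3q)^q\ge900\ell^q$.

\begin{claim}\label{cl:dual}
If $O$ is balanced and some edge joins $O$ to an orbit $O'$, then every shifted family is at least as dense in $O^*$ as in $O'$.
\end{claim}
\begin{proof}
Let $A\in O$ and $B\in O'$ be adjacent. Define $A^*\in O^*$ by taking for $P$ the first $t-1$ points of $A$, and for $Q$ the last $s-1$ points of $A^c$. Since $|B\cap A|\le t-1$ and $|A^c\setminus B|\le s-1$, we have $|B\cap[i]|\le|A^*\cap[i]|$ for all $i$. So left moves lead from $B$ to $A^*$. A move inside the head or the tail keeps the orbit. Any other left move remains a left move after applying any element of $\Gamma$, so it does not decrease the density.
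\end{proof}

Let $\alpha_O$ be the density of $\C$ in $O$. Put $\alpha'_O=\min\{\alpha_O,1-\alpha_{O^*}\}$ if $O$ is balanced, and $\alpha'_O=0$ otherwise. At least a fraction $\alpha_O+\alpha_{O^*}-1$ of the above edges between $O$ and $O^*$ lie inside $\C$. Hence
\[
\varepsilon:=\sum_O(\alpha_O-\alpha'_O)|O|\le\frac{e(\C,\C)}{900\ell^q}+o(\delta_0)\le\frac z{450}+o(\delta_0).
\]
If a balanced orbit $O$ is not in $\I'$, then $O^*\subseteq\I'$, by maximality and Claim~\ref{cl:dual}. So $|\C\setminus\I'|\le\varepsilon+2|\I'\setminus\C|$, and therefore $z\le\varepsilon+12L\delta^+$. It follows that $z$, $\varepsilon$ and $|\C\sd\I'|$ are all $O(L\delta^+)$. This proves the first assertion.

For the second, we round the weights $\alpha'_O$ to an independent set. Choose $\lambda\in(0,1/2)$ and $W\in\W$ uniformly and independently. Take all of $O$ if $\alpha'_O>1-\lambda$, and take $O\cap\F_W$ if $\lambda<\alpha'_O\le1-\lambda$. By Claim~\ref{cl:dual}, $\alpha'_O+\alpha'_{O'}\le1$ whenever an edge joins $O$ and $O'$, even if $O=O'$. So the resulting family is independent. With $\mu=1-2M/|V|$, it contains a given member of $O$ with probability $\alpha'_O-\mu\min\{\alpha'_O,1-\alpha'_O\}$. Since $\I'$ is a union of orbits,
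\[
\sum_O\min\{\alpha'_O,1-\alpha'_O\}|O|\le|\C\sd\I'|+\varepsilon=O(L\delta^+).
\]
If $\ell=m^{0.48}$, then $\mu L=o(1)$ by~\eqref{eq:half}. Taking expectations gives
\[
M\ge|\C|-\varepsilon-o(\delta^+)\ge M-\delta^++z-z/450-o(\delta^+),
\]
and so $z\le1.1\delta^+$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:near}]
Write $\F=\F_W$. The sets $\I$ in question with $|N(\I)\cap\F|>m^{0.01}\rho$ number at most $\binom{|V|}{\le2\rho}2^{|\F|-m^{0.01}\rho}=o(2^{|\F|})$. For the others we build a two-sided container in the manner of Sapozhenko~\cite{Sap}. Put $\psi=m^{0.9q}=o(d)$, and start with $\T_1=\T_2=\emptyset$.

While some member of $\I\setminus\F$ has more than $\psi$ neighbors in $\F\setminus N(\T_1)$, add it to $\T_1$. At the end let $g=|\F\cap N(\T_1)|$. Then $|\T_1|\le g/\psi$, and $\psi<g\le m^{0.01}\rho$ by Lemma~\ref{lem:deg}. Let $\cS_1$ consist of the vertices outside $\F$ with at most $\psi$ neighbors in $\F\setminus N(\T_1)$. By Theorem~\ref{thm:exp}(i), $|\cS_1|\le2g$.

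Next, while some member of $\I\cap\F$ has more than $\psi$ neighbors in $\cS_1\setminus N(\T_2)$, add it to $\T_2$. Then $|\T_2|\le2g/\psi$. Let $\cS=\cS_1\setminus N(\T_2)$, and let $\R$ consist of the vertices of $\F\setminus N(\T_1)$ with at most $\psi$ neighbors in $\cS$. The pair $(\T_1,\T_2)$ determines $\cS$ and $\R$, and $\I\subseteq\cS\cup\R$.

Let $f=|\F\setminus\R|\ge g$, and let $\nu$ be the size of a largest matching between $\cS$ and $\R$. By K\H{o}nig's theorem, $e(\cS,\R)\le\psi\nu$. The set $\cS\cup\R$ has at most $2^{|\F|-f+|\cS|}(3/4)^\nu\le2^{|\F|-(f-|\cS|+0.4\nu)}$ independent subsets. Theorem~\ref{thm:exp}(ii), with $K=\min\{\ln(b/2g),\sqrt m\}$, gives
\[
f-|\cS|+0.4\nu\ge\max\Big\{\frac{c\sqrt K}m|\cS|,\ g-|\cS|\Big\}=\Omega\Big(\frac{g\sqrt K}m\Big).
\]
For given $g$, the logarithm of the number of pairs $(\T_1,\T_2)$ is
\[
O\Big(\frac g\psi\ln\frac{|V|\psi}g\Big)=O\Big(\frac g{m^{1.8}}\ln\frac b{2g}\Big)=o\Big(\frac{g\sqrt K}m\Big).
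\]
Here we used $\frac q8\ln m\le\ln(b/2g)\le n$. Since $K\to\infty$, the total count is at most $\sum_{g>\psi}2^{|\F|-g/m}=o(2^{|\F|})$.
\end{proof}

\section{Proof of Theorem~\ref{thm:exp}}\label{sec:exp}

A family in $X_j$ has neighbors in both $Y_j$ and $Y_{j-1}$. The first neighborhood reflects its edge boundary, and the second its vertex boundary. As in the work of Margulis~\cite{Mar} and Talagrand~\cite{Tal}, these cannot both be small.

In this section we identify $A\in X_j$ with $\tilde A$. A \emph{swap} exchanges a point of such a set with a point outside it, both in $W$ or both in $W^c$. The \emph{shade} of $\A\subseteq X_j$ consists of the members of $X_{j+1}$ that contain a member of $\A$. Let $K$ be as in Theorem~\ref{thm:exp}(ii).

\begin{lemma}\label{lem:slice}
Let $j\le2J$, and let $\A\subseteq X_j$ have density $\alpha\le\exp(-K/2)$. Let $\alpha+v$ be the density of the sets within one swap of $\A$, and let $\alpha+v'$ be the density of its shade. Then
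\[
v'\ge cK\alpha/m\qquad\text{and}\qquad vv'\ge cK\alpha^2/m.
\]
\end{lemma}
\begin{proof}
Choose $Z\in X_j$ uniformly. In each of the blocks $W$ and $W^c$, choose a uniformly random maximum matching between the points inside $Z$ and those outside $Z$. Swapping along subsets of the matched pairs gives a cube $Q\subseteq X_j$. Given $Q$, the set $Z$ is uniform in $Q$. Let $p$ be the density of $\A$ in $Q$.

Condition on $Z$, and let $Z'$ be a uniform point of $Q$. Consider a block whose two parts have sizes $\ell\le\ell'$. We have $\ell'-\ell=O(\sqrt\ell)$. The number $i$ of swaps made in this block is binomial with parameters $\ell$ and $1/2$, and each particular outcome with $i$ swaps has probability $2^{-\ell}/\binom{\ell'}i$. If $|i-\ell/2|\le\epsilon\sqrt{K\ell}$, then by Stirling's formula this is at most $\exp(O(1+\epsilon^2K))/\binom{\ell+\ell'}\ell$. Taking $\epsilon$ to be a small constant and using Chernoff's bound,
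\[
\E[p\mid Z]=\Pr(Z'\in\A\mid Z)\le4\exp(-2\epsilon^2K)+\alpha\exp(O(1+\epsilon^2K))\le\exp(-2c_0K)
\]
for an absolute $c_0>0$. By Markov's inequality, the event $\mathcal G=\{p\le\exp(-c_0K)\}$ satisfies $\E[p\mathbf 1_{\mathcal G}]=\Pr(Z\in\A\text{ and }\mathcal G)\ge\alpha/2$. Applying Theorem~\ref{thm:tal} in each such cube, we get
\[
\E h_\A(Z)\ge cK\alpha,\qquad\E\sqrt{h_\A(Z)}\ge c\sqrt K\alpha .
\]

Now let $Z''$ arise from $Z$ by a random swap in a fixed block. Adding to $Z\cup Z''$ a random new point of the other block gives a uniform member of $X_{j+1}$. It lies in the shade whenever $Z$ or $Z''$ lies in $\A$. So $\Pr(Z\notin\A,\,Z''\in\A)\le v'$, and hence $\E h_\A\le nv'$. Also $\Pr(h_\A>0)\le v$, so $(\E\sqrt{h_\A})^2\le nvv'$ by Cauchy--Schwarz.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exp}]
By K\H{o}nig's theorem, there are $\cS_0\subseteq\cS$ and $\R_0\subseteq\R$ with no edges between them and $|\cS\setminus\cS_0|+|\R\setminus\R_0|=\nu$. Let $W$ be an initial segment. Then $\mathcal H:=V\setminus X_{\ge i}$ and $Y_{\ge i}$ are shifted, and no edge joins them. Shift the four families $\mathcal H\cup\cS$, $\mathcal H\cup\cS_0$, $\R$ and $\R_0$ fully. This keeps all sizes and inclusions and increases no edge count. So we may assume that the densities of $\cS$ and of $\cS_0$ in $X_j$ are non-increasing for $j\ge i$.

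Let $\A\subseteq X_{\ge i}$ have non-increasing densities $\alpha_j$, and put $\Sigma(\A):=\kappa\sum_{j\le J}j|\A\cap X_j|$. Apply~\eqref{eq:levels}, using $\alpha_j\le\alpha_J$ for $j>J$ and $\Sigma(\A)=\Omega(\kappa J^2b\alpha_J)$. We obtain
\begin{equation}\label{eq:sigma}
\sum_{j\ge i}\alpha_j(|X_j|-|Y_j|)=O(\Sigma(\A)),\qquad c\kappa|\A|\le\Sigma(\A)\le\kappa J|\A|.
\end{equation}

The graph between $X_j$ and $Y_j$ is biregular, and its degrees in $Y_j$ are at least $d$. So if $\cS$ has density $\alpha_j$ in $X_j$, then $\alpha_j|Y_j|\le|Y_j\setminus\R|+e(\cS\cap X_j,\R)/d$. Summing over $j$ gives
\begin{equation}\label{eq:weak}
|\cS|-f\le e(\cS,\R)/d+O(\Sigma(\cS)).
\end{equation}
Since $\kappa J=o(1)$, this proves (i).

For (ii), let $\alpha_j$ now be the density of $\cS_0$ in $X_j$, and let $\beta_j$ be the density of $Y_j\setminus\R_0$ in $Y_j$ (with $\beta_j=1$ if $Y_j=\emptyset$). Then $\alpha_j=O(\exp(-K))$, and $g_j:=\beta_j-\alpha_j\ge0$ by biregularity. Put $\omega=c_1K(t-1)/m=o(1)$, where $c_1$ is a small absolute constant.

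\begin{claim}\label{cl:trade}
For $i\le j\le J$ we have $g_j\ge\omega\alpha_j$. For $i<j\le J$ and $0\le\lambda\le1$ we have
\[
g_j+\lambda^2(\beta_{j-1}-\alpha_j)\ge\lambda\sqrt\omega\,\alpha_j .
\]
\end{claim}
\begin{proof}
For $j>i$ we have $\beta_{j-1}\ge\alpha_{j-1}\ge\alpha_j$, so both statements are trivial if $\beta_j\ge2\alpha_j$. Assume otherwise. Let $\A_0=\cS_0\cap X_j$, and let $\A_{l+1}$ be the shade of $\A_l$.

For $B\in Y_j$, the complement of $\tilde B$ has type $(r+j+t-1,u+j+s-1)$. Let $l\le t-1$, choose $B$ uniformly, and choose a random subset of this complement of type $(r+j+l,u+j+l)$. It is uniform in $X_{j+l}$, and if it lies in $\A_l$ then $B\notin\R_0$. So the densities of $\A_0,\dots,\A_{t-1}$ all lie in $[\alpha_j,\beta_j]$. Hence some $\A_l$ with $l\le t-2$ has $v'\le g_j/(t-1)$, in the notation of Lemma~\ref{lem:slice}.

If $j>i$, make the same choice with $B\in Y_{j-1}$, which is possible as $l\le t-2$. If the random subset is within one swap of $\A_l$, then $|\tilde A\cap\tilde B|\le1$ for some $A\in\A_0$, and so $B\notin\R_0$. Thus $\A_l$ has $v\le\beta_{j-1}-\alpha_j$. Lemma~\ref{lem:slice} now gives $g_j\ge\omega\alpha_j$ and, for $j>i$, $g_j(\beta_{j-1}-\alpha_j)\ge\omega\alpha_j^2$. The AM--GM inequality finishes the proof.
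\end{proof}

Since $K/q\ge\frac18\ln m$, we have
\[
\sqrt\omega/J=\Theta\big(\kappa\sqrt{K/q}\big),\qquad\sqrt\omega J=\Theta\big((t-1)\sqrt{K/q}\big)\to\infty .
\]
Put $\sigma=\sum_{j=i}^Jj\alpha_j$, and apply Claim~\ref{cl:trade} with $\lambda_j=(j-i)/J$. This gives $g_i\ge\frac{\sqrt\omega}{3J}\,i\alpha_i$ and
\[
g_j+g_{j-1}+\lambda_j^2(\alpha_{j-1}-\alpha_j)\ge\frac{\sqrt\omega}{3J}\,j\alpha_j\qquad(i<j\le J).
\]
Summation by parts gives $\sum_{i<j\le J}\lambda_j^2(\alpha_{j-1}-\alpha_j)\le2\sigma/J^2$. Therefore
\[
3\sum_{j=i}^Jg_j\ge\Big(\frac{\sqrt\omega}{3J}-\frac2{J^2}\Big)\sigma=\Omega\big(\kappa\sigma\sqrt{K/q}\big).
\]
Recall that $|X_j|$ and $|Y_j|$ are $\Theta(b)$ for $j\le J$. By~\eqref{eq:sigma}, there is $\Lambda=\Theta(\sqrt{K/q})$ such that
\[
|Y_{\ge i}\setminus\R_0|-|\cS_0|=\sum_{j\ge i}g_j|Y_j|-\sum_{j\ge i}\alpha_j(|X_j|-|Y_j|)\ge\Lambda\,\Sigma(\cS_0).
\]
The left side equals $f-|\cS|+\nu$. Also $\Sigma(\cS_0)\ge\Sigma(\cS)-\kappa J\nu$, and $\Lambda\kappa J=o(1)$ because $K\le\sqrt m$. Thus
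\begin{equation}\label{eq:strong}
|\cS|-f\le2\nu-\Lambda\,\Sigma(\cS).
\end{equation}
Add $19/20$ times~\eqref{eq:weak} to $1/20$ times~\eqref{eq:strong}. As $\Lambda\to\infty$, we get
\[
|\cS|-f\le\frac{e(\cS,\R)}d+\frac\nu{10}-\frac\Lambda{40}\Sigma(\cS).
\]
Finally, $\Lambda\,\Sigma(\cS)=\Omega(\sqrt K|\cS|/m)$ by~\eqref{eq:sigma}, which proves (ii).
\end{proof}

\end{document}
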